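\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{Capacity and the magnetisation of the critical Ising model in dimensions five and above}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\zd}{\mathbb{Z}^d}
\newcommand{\gh}{\mathfrak{g}}
\newcommand{\Capa}{\operatorname{Cap}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\E}{\mathcal{E}}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}

\begin{document}
\maketitle

\begin{abstract}
\noindent If the spins of the critical Ising model on $\zd$, $d\geq5$, are fixed to be $+1$ outside a box of radius $n$, the magnetisation at the centre is known to be of order $1/n$. We determine the order of the magnetisation at every site when the spins are fixed on an arbitrary set. It is given, up to constants depending only on $d$, by a Wiener series for a nonlinear $L^3$ capacity. This is the lattice counterpart of a theorem of Pemantle and Peres for trees. As an application we find the magnetisation produced by a flat defect of any codimension, with a logarithmic correction in codimension three.
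\end{abstract}

\section{Introduction and main results}

\subsection{Introduction}

Let $\la\cdot\ra$ denote the nearest-neighbour Ising model on $\zd$ at its critical inverse temperature $\beta_c$, in zero field. For finite $A\subset\zd$ put
\[
m_A(x)=\la\sigma_x\mid \sigma_a=+1\text{ for all }a\in A\ra .
\]
This increases with $A$, and for infinite $A$ we take the supremum over finite subsets. Thus $m_A$ is the magnetisation in the domain $\zd\setminus A$ with plus boundary conditions. Equivalently, $m_A(x)$ is the probability that $x$ is connected to $A$ in the critical FK--Ising model with $A$ wired. The problem we consider is how $m_A(x)$ depends on the geometry of $A$.

On trees there is a complete answer. Lyons \cite{Ly} found the critical temperature of a general tree, and Pemantle and Peres \cite{PP} showed that the effect of plus boundary conditions is measured by an $L^3$ capacity. On $\zd$ with $d\geq5$, the case of a single point is the two-point function, whose order is given by the infrared bound \cite{FSS} and a lower bound of Duminil-Copin and Panis \cite{DP}. For the complement of a box of radius $n$, Handa, Heydenreich and Sakai \cite{HHS} obtained a mean-field bound on the one-arm exponent. The exact order $1/n$ was proved by van Engelenburg, Garban, Panis and Severo \cite{EGPS} using an entropic inequality. To our knowledge the order of $m_A$ for general $A$ has not been determined.

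Capacities have recently been used to study connections to arbitrary sets in other critical models, including high-dimensional percolation \cite{ASS}, the metric-graph free field \cite{GFF}, and loop soups and SLE \cite{Crit}. Here the set $A$ changes the measure, and the appropriate capacity is nonlinear. Landau theory suggests that $m_A$ should behave like the maximal solution of $\Delta u=u^3$ outside $A$. Labutin \cite{La} and Marcus and V\'eron \cite{MV} estimated such solutions by Wiener series in the Bessel capacity $C_{2,3/2}$. We prove that the Ising magnetisation obeys the corresponding estimate, although it satisfies no closed equation of this kind.

\subsection{Main results on magnetisation and capacity}

Throughout $d\geq5$ and $|\cdot|$ is the supremum norm. The letters $c,C$ denote positive constants that depend only on $d$, as do the constants implicit in $\lesssim$ and $\asymp$. Let $\phi(x)=\max\{1,|x|\}^{2-d}$, and write $\phi\mu(z)=\sum_y\phi(z-y)\mu(y)$. The \emph{capacity} of a non-empty finite set $A$ is defined by
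\begin{equation}\label{cap}
\frac1{\Capa(A)^2}=\min_{\mu}\sum_{z\in\zd}\phi\mu(z)^3 ,
\end{equation}
the minimum being over probability measures on $A$. We set $\Capa(\emptyset)=0$. This is the discrete form of $C_{2,3/2}$. Let $S_k(x)=\{z:2^k\leq|z-x|<2^{k+1}\}$.

\begin{theo}\label{main}
Let $d\geq5$. For every $A\subset\zd$ and every $x\notin A$,
\begin{equation}\label{wiener}
m_A(x)\ \asymp\ \sum_{k=0}^\infty 2^{-k(d-2)}\Capa\big(A\cap S_k(x)\big).
\end{equation}
\end{theo}

No regularity of $A$ is assumed. Seen from a distance, a finite set acts as a point source whose strength is its capacity.

\begin{cor}\label{far}
If $A$ is finite and non-empty and $r=\dist(x,A)\geq\max\{1,\operatorname{diam}A\}$, then $m_A(x)\asymp r^{2-d}\Capa(A)$.
\end{cor}

\begin{cor}\label{flat}
Let $A=\mathbb{Z}^{d-p}\times\{0\}^p$ with $1\leq p<d$, and let $r=\dist(x,A)\geq2$. Then
\[
m_A(x)\ \asymp\
\begin{cases}
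r^{-1}&(p=1,2),\\
r^{-1}(\log r)^{-1/2}&(p=3),\\
r^{2-p}&(p\geq4).
\end{cases}
\]
\end{cor}

Theorem \ref{main} also contains the $1/n$ law of \cite{EGPS} for $d\geq5$, which is not used in the proof. We do not treat $d=4$.

The lower bound in \eqref{wiener} comes from a third-order expansion in a magnetic field. The upper bound is the main task. We write $m_A(x)$ as a sum over paths from $x$ to $A$, and show in Section \ref{secscreen} that the magnetisation a path meets on its way reduces its weight. In Section \ref{secupper} an induction over dyadic cubes compares this screening with the equilibrium potential of $A$.

\section{Capacities and backbones}

We use the following elementary estimates, the first two of which require $d\geq5$:
\begin{equation}\label{conv}
\sum_z\phi(u-z)\phi(z-v)\lesssim\max\{1,|u-v|\}^{4-d},\qquad
\sum_z\phi(u-z)^2\phi(z-v)\lesssim\phi(u-v),
\end{equation}
and, for $1\leq\ell\leq a\leq|x|$ and each fixed $c>0$,
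\begin{equation}\label{tail}
\ell^{2-d}e^{-c|x|/\ell}+\ell^{-d}\sum_{|v|\geq a}\phi(x-v)e^{-c|v|/\ell}\ \lesssim\ e^{-ca/(2\ell)}\phi(x).
\end{equation}
For \eqref{tail}, split the sum according to whether $|v-x|\geq|x|/2$.

\subsection{Capacity, energy and dyadic cubes}

A \emph{cube} is a dyadic cube $R\subset\zd$ of side $\ell(R)\in\{1,2,4,\dots\}$. For a finite measure $\mu$ let
\[
\E(\mu)=\sum_R\mu(R)^3\ell(R)^{6-2d},
\]
and let $\E_Q(\mu)$ be the same sum over $R\subset Q$. If $\mu$ is supported by $Q$ then $\E_Q(\mu)\leq\E(\mu)\leq2\E_Q(\mu)$. The next lemma is a case of Wolff's inequality \cite{HW}.

\begin{lem}\label{wolff}
For every finite measure $\mu$ we have $\sum_z\phi\mu(z)^3\asymp\E(\mu)$.
\end{lem}
\begin{proof}
We have $\phi\mu(z)\gtrsim\sum_{R\ni z}\mu(R)\ell(R)^{2-d}$. Cubing and keeping the diagonal terms gives the lower bound. Conversely, $\phi\mu(z)\lesssim\sum_r r^{2-d}\mu(B(z,r))$, with $r$ running over the powers of $2$. Put $v_r(y)=r^{3-d}\mu(B(y,2r))$. Expand the cube, order the three radii, and sum over $z$ in the smallest ball. This gives
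\[
\sum_z\phi\mu(z)^3\lesssim\int\sum_{r\leq r'}\frac r{r'}\,v_r v_{r'}\,d\mu\lesssim\int\sum_r v_r^2\,d\mu\lesssim\E(\mu).
\]
The last step holds because $B(y,2r)$ is covered by boundedly many cubes of side $r$.
\end{proof}

Fix a finite set $A$. For a cube $Q$ meeting $A$, let $\kappa(Q)^{-2}$ be the minimum of $\E_Q$ over probability measures on $A\cap Q$. Otherwise let $\kappa(Q)=0$. Then
\begin{equation}\label{kappa}
\kappa(Q)\asymp\Capa(A\cap Q),\qquad \kappa(R)\leq\sqrt2\,\kappa(Q)\quad(R\subset Q).
\end{equation}
We need the equilibrium inequality at every point of $A\cap Q$. It follows from Frostman's perturbation argument, as in \cite[Lemma 2.1]{Fa} for quadratic energies.

\begin{lem}\label{equil}
$\kappa(Q)$ is the minimum of $\sum_{R\subset Q}a(R)^{3/2}\ell(R)^{d-3}$ over all $a\geq0$ such that $\sum_{z\in R\subset Q}a(R)\geq1$ for every $z\in A\cap Q$.
\end{lem}
\begin{proof}
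Assume $A\cap Q\neq\emptyset$, write $\kappa=\kappa(Q)$, and let $\nu$ minimise $\E_Q$. Differentiating $\E_Q((1-\lambda)\nu+\lambda\delta_z)$ at $\lambda=0$ gives
\[
\sum_{z\in R\subset Q}\nu(R)^2\ell(R)^{6-2d}\geq\kappa^{-2}\qquad(z\in A\cap Q).
\]
So $a(R)=\kappa^2\nu(R)^2\ell(R)^{6-2d}$ is allowed, and its cost is $\kappa$. For any allowed $a$, H\"older's inequality gives
$1\leq\sum a(R)\nu(R)\leq\big(\sum a(R)^{3/2}\ell(R)^{d-3}\big)^{2/3}\kappa^{-2/3}$.
\end{proof}

\subsection{Correlation inequalities}

Let $\Lambda\subset\zd$ be a finite box, and join each of its vertices to a ghost vertex $\gh$ with $\sigma_\gh=+1$. Given edge weights $t_e\in[0,1]$, let $\la\cdot\ra_t$ be the expectation for the measure proportional to $\prod_e(1+t_e\sigma_e)$, where $\sigma_e=\sigma_u\sigma_v$ for $e=uv$. The coupling constant of $e$ is $\operatorname{artanh}t_e$. Lattice edges will always have weight at most $t_c=\tanh\beta_c$.

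We write $t^\circ$ for $t$ with all ghost weights set to $0$, and $t\setminus F$ for $t$ with the weights on $F$ set to $0$. Let $t_A$ give weight $t_c$ to the lattice edges, weight $1$ to the ghost edges at $A$, and weight $0$ to the other ghost edges. For finite $A$, $\la\sigma_x\ra_{t_A}$ increases to $m_A(x)$ as $\Lambda\uparrow\zd$. Let $G(u,v)=\la\sigma_u\sigma_v\ra$, $\sigma_S=\prod_{z\in S}\sigma_z$, and $\la f;g\ra=\la fg\ra-\la f\ra\la g\ra$.

We use the following classical facts, valid in every dimension.

\begin{itemize}
\item[(a)] \emph{Griffiths' inequalities.} $\la\sigma_S\ra_t$ is non-negative and non-decreasing in $t$.

\item[(b)] \emph{The GHS inequality} \cite{GHS}. We have $\la\sigma_u;\sigma_z\ra_t\leq\la\sigma_u\sigma_z\ra_{t^\circ}\leq G(u,z)$ and
\[
\la\sigma_u;\sigma_z\sigma_{z'}\ra_t\leq\la\sigma_u;\sigma_z\ra_t\la\sigma_{z'}\ra_t+\la\sigma_u;\sigma_{z'}\ra_t\la\sigma_z\ra_t .
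\]

\item[(c)] \emph{Lebowitz's inequality} \cite{Le}. If $t\geq t'$ then
\[
\la\sigma_S\sigma_T\ra_t-\la\sigma_S\sigma_T\ra_{t'}\geq\big|\la\sigma_S\ra_t\la\sigma_T\ra_{t'}-\la\sigma_T\ra_t\la\sigma_S\ra_{t'}\big| .
\]

\item[(d)] \emph{The Simon--Lieb inequality}, in the form given in \cite{DT}. If $v\in S\subset\Lambda$ and $T\in(\Lambda\cup\{\gh\})\setminus S$, then
\[
\la\sigma_v\sigma_T\ra_t\leq\sum_{y\in S,\,z\notin S}\la\sigma_v\sigma_y\ra_{t|S}\;t_{yz}\,\la\sigma_z\sigma_T\ra_t,
\]
where $t|S$ keeps only the edges inside $S$.

\item[(e)] \emph{The Messager--Miracle-Sol\'e inequality} \cite{MMS}. Let $\Theta$ be the reflection in a hyperplane $\{x_i=n/2\}$ or $\{x_i\pm x_j=n\}$, $n\in\mathbb Z$. If $S$ and $y$ lie in the same closed half-space bounded by it, then $\la\sigma_S\sigma_{\Theta y}\ra\leq\la\sigma_S\sigma_y\ra$.

\item[(f)] \emph{A consequence of the switching lemma} \cite{Ai,AF}. Let $\mathcal C$ be the cluster of $\gh$ in the sum of two independent sourceless random currents with weights $t$. Then
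\[
\mathbb P(z\in\mathcal C)=\la\sigma_z\ra_t^2,\qquad
\la\sigma_u;\sigma_v\ra_t=\mathbb E\big[1_{u,v\notin\mathcal C}\,\la\sigma_u\sigma_v\ra_{t|(\Lambda\setminus\mathcal C)}\big].
\]
Ghost edges of weight $1$ are included by taking limits.
\end{itemize}

We also need two results for $d\geq5$. Let $L(\beta)$ be the least $k\geq1$ for which some finite $S\ni0$ of diameter at most $2k$ satisfies
\[
\beta\sum_{y\in S,\ z\notin S,\ z\sim y}\la\sigma_0\sigma_y\ra_{S,\beta}<\tfrac12,
\]
with $L(\beta_c)=\infty$. Here $\la\cdot\ra_{S,\beta}$ has free boundary conditions. Duminil-Copin and Panis \cite{DP} proved that $\la\sigma_0\sigma_x\ra_\beta\geq c|x|^{2-d}$ for $\beta\leq\beta_c$ and $C\leq|x|\leq cL(\beta)$. Aizenman \cite{Ai} proved that $\sum_x\la\sigma_0\sigma_x\ra_\beta\lesssim(\beta_c-\beta)^{-1}$ for $\beta<\beta_c$. Together with the infrared bound \cite{FSS}, these give
\begin{equation}\label{input}
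G(u,v)\asymp\phi(u-v),\qquad L(\beta)\lesssim(\beta_c-\beta)^{-1/2}\quad(\beta<\beta_c).
\end{equation}

\begin{lem}\label{decay}
Let $\ell\geq1$, $U\subset\zd$ and $T\notin U$. Suppose that the lattice edges inside $U$ have weight at most $(1-\ell^{-2})t_c$ and that the ghost edges at $U$ have weight $0$. Then $f(v)=\la\sigma_v\sigma_T\ra_t$ satisfies
\[
f(v)\leq Ce^{-c\dist(v,\zd\setminus U)/\ell}\max_{U\cap\Lambda}f\qquad(v\in U\cap\Lambda).
\]
\end{lem}
\begin{proof}
The couplings inside $U$ are at most $\beta_c-c\ell^{-2}$. By (a), (d) and \eqref{input}, $f(v)\leq\frac12\max_{|z-v|\leq C\ell}f(z)$ whenever $B(v,C\ell)\subset U$. Now iterate.
\end{proof}

\begin{lem}\label{harnack}
Let $r\geq1$ be an integer and $A\cup\{y\}\subset B(0,r)$. If $|z|\geq(2d+2)r$ then $m_A(z)\leq m_A(y)$.
\end{lem}
\begin{proof}
Since $m_A(y)=\sum_{S\subset A}\la\sigma_S\sigma_y\ra/\sum_{S\subset A}\la\sigma_S\ra$, fact (e) shows that reflecting a point into a half-space containing $A$ does not decrease $m_A$. We may assume $z_1=|z|$. Reflections in coordinate hyperplanes bring $z_2,\dots,z_d$ into $[-r,r]$. While $z_1\geq3r+1$, a diagonal reflection changes any one of these coordinates by $\pm1$ and lowers $z_1$ by $1$. After at most $2r(d-1)$ such moves we have $z_i=y_i$ for $i\geq2$ and $z_1\geq4r$. Finally reflect in $\{x_1=(z_1+y_1)/2\}$.
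\end{proof}

\subsection{Backbones}

We recall the backbone expansion \cite{Ai,AF} in its high-temperature form. Let $Z(t)$ be the sum of $\prod_{e\in\eta}t_e$ over edge sets $\eta$ with all degrees even. It is a constant multiple of $\sum_\sigma\prod_e(1+t_e\sigma_e)$, so
\begin{equation}\label{dz}
\frac{\partial\log Z}{\partial t_e}=\frac{\la\sigma_e\ra_t-t_e}{1-t_e^2}.
\end{equation}
Order the edges at each vertex of $\Lambda$, with the ghost edge last. A step from $v$ along $e$ \emph{examines} $e$ and all earlier edges at $v$. A \emph{trail} is a walk that never leaves $\gh$ and never uses an edge examined at a previous step. For a trail $\gamma$ with set of examined edges $\tilde\gamma$, put
\[
\rho_t(\gamma)=t(\gamma)\,\frac{Z(t\setminus\tilde\gamma)}{Z(t)},\qquad\text{where } t(\gamma)=\prod_{e\in\gamma}t_e .
\]
We write $\gamma:x\to T$ for a trail from $x$ stopped on its first arrival at $T$.

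An edge set whose odd vertices are $x$ and $T$ determines such a trail: always take the first unexamined edge of the set. Hence, if $T=\gh$ or if all ghost weights vanish,
\begin{equation}\label{B1}
\la\sigma_x\sigma_T\ra_t=\sum_{\gamma:x\to T}\rho_t(\gamma).
\end{equation}
Directly from the definition,
\begin{equation}\label{B2}
\rho_t(\gamma_1\gamma_2)=\rho_t(\gamma_1)\rho_{t\setminus\tilde\gamma_1}(\gamma_2).
\end{equation}
By \eqref{dz} and (a), $Z(t\setminus F)/Z(t)$ is non-increasing in $t$. So $\rho_t(\gamma)s(\gamma)\leq\rho_{ts}(\gamma)$ for any factors $s_e\in[0,1]$. In the setting of \eqref{B1} it follows that, for every edge set $F$,
\begin{equation}\label{B3}
\sum_{\gamma:x\to T}\rho_{t\setminus F}(\gamma)s(\gamma)\leq\la\sigma_x\sigma_T\ra_{ts}.
\end{equation}

Three consequences will be used repeatedly.
\begin{itemize}
\item Taking $s$ to vanish on suitable ghost edges gives $m_{A\cup B}\leq m_A+m_B$.
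\item The quantity $\Gamma_t(x,y)=\sum_{\gamma:x\to y}\rho_t(\gamma)$, $y\in\Lambda$, is at most $G(x,y)$.
\item The trails $x\to y$ whose first visits to $z_1,\dots,z_k$ occur in this order have total weight at most $G(x,z_1)G(z_1,z_2)\cdots G(z_k,y)$.
\end{itemize}

\begin{lem}\label{cut}
Suppose that $T=\gh$ or that all ghost weights vanish. Let $s_e,s'_e\in[0,1]$, with $s'=1$ on ghost edges. Put $p(v)=\max_{e\ni v}(1-s'_e)$ and $f(v)=\la\sigma_v\sigma_T\ra_{tss'}$. Then
\[
\sum_{\gamma:x\to T}\rho_t(\gamma)s(\gamma)\leq f(x)+(d+1)\sum_{v\in\Lambda}p(v)\Gamma_t(x,v)f(v).
\]
\end{lem}
\begin{proof}
If $\gamma$ has edges $e_1,e_2,\dots$ then $1=s'(\gamma)+\sum_i(1-s'_{e_i})\prod_{j>i}s'_{e_j}$. Insert this identity, cut $\gamma$ after its $i$th step, and apply \eqref{B2} and \eqref{B3} to the second part.

It remains to see that the trails from $x$ that end at $v$, not necessarily on first arrival, have weight at most $(d+1)\Gamma_t(x,v)$. Such a trail is a trail $x\to v$ followed by at most $d$ first-return loops at $v$. For any edge weights, these loops have total weight at most $1$. Indeed, $\rho(\gamma)$ is the probability that exploring a random even edge set from $v$ produces the loop $\gamma$.
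\end{proof}

\begin{lem}\label{trunc}
With $m(z)=\la\sigma_z\ra_t$,
\begin{align*}
\la\sigma_u\sigma_v\ra_{t^\circ}-\la\sigma_u;\sigma_v\ra_t
&\leq\sum_{\gamma:u\to v}\rho_{t^\circ}(\gamma)\min\Big\{1,\sum_{z\in\gamma}m(z)^2\Big\}\\
&\leq\sum_zG(u,z)m(z)^2G(z,v),
\end{align*}
where $z\in\gamma$ runs over the distinct vertices of $\gamma$.
\end{lem}
\begin{proof}
By \eqref{B3}, the random variable inside the expectation in (f) is at least the $\rho_{t^\circ}$-weight of the trails $u\to v$ that avoid $\mathcal C$. So the left side is at most $\sum_\gamma\rho_{t^\circ}(\gamma)\mathbb P(\gamma\text{ meets }\mathcal C)$. Now use a union bound.
\end{proof}

\section{Proofs of the magnetisation estimates}

Both sides of \eqref{wiener} are suprema over finite subsets of $A$, so we assume that $A$ is finite.

\subsection{Proof of the lower bound in Theorem \ref{main}}

Take $x=0$. Let $h\geq0$ be supported by $A$, and let $m^\lambda$ be the critical magnetisation in $\Lambda$ in the field $\lambda h$. By (b), $m^\lambda\leq\lambda Gh$, where $Gh(z)=\sum_aG(z,a)h(a)$. Integrate
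$\partial_\lambda m^\lambda(0)=\sum_ah(a)\la\sigma_0;\sigma_a\ra$
over $\lambda\in[0,1]$, using Lemma \ref{trunc}, and let $\Lambda\uparrow\zd$. This gives
\begin{equation}\label{third}
m_A(0)\geq Gh(0)-\frac13\sum_zG(0,z)\,Gh(z)^3 .
\end{equation}

Write $S_k=S_k(0)$ and $\tau_k=2^{-k(d-2)}\Capa(A\cap S_k)$. Rescaling the minimiser in \eqref{cap} gives a measure $\nu_k$ on $A\cap S_k$ whose total mass and whose energy $\sum_z\phi\nu_k(z)^3$ both equal $\Capa(A\cap S_k)$. Let $\nu=\sum_k\nu_k$, so that $G\nu(0)\gtrsim\sum_k\tau_k$.

By Lemma \ref{wolff}, $\Capa(A\cap S_k)\lesssim2^{k(d-3)}$. Hence $u_k=2^{2k/3}\tau_k$ satisfies $u_k^3\lesssim\tau_k$. For $z\in S_j$, with the origin counted in $S_0$,
\begin{align*}
\phi\nu(z)&\lesssim\sum_{|k-j|\leq1}\phi\nu_k(z)+\sum_{k>j}\tau_k+\sum_{k<j}2^{(k-j)(d-2)}\tau_k\\
&\lesssim\sum_{|k-j|\leq1}\phi\nu_k(z)+2^{-2j/3}\sum_k2^{-2|k-j|/3}u_k .
\end{align*}
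Since $\sum_{z\in S_j}\phi(z)\lesssim4^j$, Young's convolution inequality gives
\[
\sum_z\phi(z)\,\phi\nu(z)^3\lesssim\sum_k\tau_k+\sum_ku_k^3\lesssim\sum_k\tau_k .
\]
With $h=\theta\nu$ in \eqref{third} we get $m_A(0)\geq(c\theta-C\theta^3)\sum_k\tau_k$. A small constant $\theta$ completes the proof.\qed

\subsection{Screening}\label{secscreen}

Let $b=48(d+1)$ and choose a point $c_R$ in each cube $R$. With $\ell=\ell(R)$, define
\begin{gather*}
M_R(r)=\sup_{|z-c_R|\geq r}m_{A\cap R}(z),\\
q(R)=\ell^{d-2}M_R(b\ell),\qquad w(R)=q(R)^2\ell^{6-2d}=\big(\ell M_R(b\ell)\big)^2 .
\end{gather*}
We think of $q(R)$ as the charge of $A\cap R$, and of $w(R)$ as the amount by which this charge screens a diffusive path at scale $\ell$. We call $R$ \emph{$N$-regular} if $M_R(2\ell)\leq NM_R(b\ell)$.

Given a cube $Q$, we always take $\Lambda\supset A$ so large that, for all $R\subset Q$, it contains $B(c_R,24\ell(R))$ and
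\begin{equation}\label{large}
\la\sigma_z\ra_{t_{A\cap R}}\geq\tfrac12M_R(b\ell(R))\qquad\big(|z-c_R|\leq24\ell(R)\big).
\end{equation}
This is possible by Lemma \ref{harnack}. The aim of this subsection is the following estimate.

\begin{prop}\label{screen}
Given $N\geq1$ and $\epsilon>0$ there are $r_0$ and $L$, depending only on $d,N,\epsilon$, with the following property. Let $R_1\subsetneq\dots\subsetneq R_n\subset Q$ be $N$-regular cubes, with sides $r_i\geq r_0$, such that
\[
w(R_i)\geq r_i^{-1/2}\ \text{ for all }i,\qquad\sum_iw(R_i)\geq L .
\]
If $|y-c_{R_i}|\leq2r_i$ for all $i$ and $|x-y|\geq40r_n$, then $\Gamma_{t_A}(x,y)\leq\epsilon\,\phi(x-y)$.
\end{prop}

We need two lemmas. The first says that a zero-field trail usually has order $r^2$ points in an annulus of radius $r$ near which it is not too dense. Put $V_\gamma(u)=\sum_{z\in\gamma}G(u,z)$.

\begin{lem}\label{good}
Given $\eta>0$ there are $\alpha>0$ and $P,r_*<\infty$ such that the following holds for $r\geq r_*$ and $|x-y|\geq40r$. Except for a set of $\rho_{t_\emptyset}$-weight at most $\eta\,\phi(x-y)$, every trail $\gamma:x\to y$ has at least $\alpha r^2$ distinct vertices $u$ with
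\[
10r\leq|u-y|\leq20r\quad\text{and}\quad V_\gamma(u)\leq P .
\]
Here $r$ is an integer, and $\alpha,P,r_*$ depend only on $d$ and $\eta$.
\end{lem}
\begin{proof}
Let $\mathcal A$ be the annulus in the statement and let $\ell=\xi r\geq2$, where $\xi$ is small. Put $s=1-\ell^{-2}$ on edges inside $\mathcal A$, and $s'=1-\ell^{-2}$ on edges inside $\{|z-y|\geq20r\}$. Both factors equal $1$ elsewhere.

Lemma \ref{decay} with $U=\{|z-y|\geq10r\}$ shows that
\[
\la\sigma_v\sigma_y\ra_{t_\emptyset ss'}\lesssim r^{2-d}e^{-c|v-y|/\ell}\qquad(|v-y|\geq20r).
\]
By Lemma \ref{cut} and \eqref{tail}, $\sum_\gamma\rho_{t_\emptyset}(\gamma)s(\gamma)\lesssim e^{-c/\xi}\phi(x-y)$. A trail with at most $\ell^2$ edges inside $\mathcal A$ has $s(\gamma)\geq1/4$. So we can fix $\xi$ such that these trails weigh at most $\frac12\eta\,\phi(x-y)$. Every other trail has at least $\ell^2/d$ vertices in $\mathcal A$.

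Next, by \eqref{conv},
\begin{align*}
\sum_\gamma\rho_{t_\emptyset}(\gamma)\sum_{u\in\gamma\cap\mathcal A}V_\gamma(u)
&\leq\sum_{u\in\mathcal A}\sum_zG(u,z)^2\big[G(x,u)G(z,y)+G(x,z)G(u,y)\big]\\
&\lesssim\sum_{u\in\mathcal A}G(x,u)G(u,y)\lesssim r^2\phi(x-y).
\end{align*}
By Markov's inequality, the trails with more than $\ell^2/(2d)$ vertices in $\mathcal A$ at which $V_\gamma>P$ weigh at most $CP^{-1}\xi^{-2}\phi(x-y)$. Take $P$ large and $\alpha=\xi^2/(2d)$.
\end{proof}

The second lemma says that a magnetisation of size $m$ raises the two-point function by order $m^2$, at a suitable fixed separation.

\begin{lem}\label{energy}
Given $N\geq1$ there are an integer $D$ and a number $r_*$, depending only on $d$ and $N$, with the following property. Let $r\geq r_*$ be an integer, $m\geq r^{-5/4}$ and $|u-v|=D$. Suppose that $\la\sigma_u\ra_t,\la\sigma_v\ra_t\geq m/4$, and that $\la\sigma_z\ra_t\leq Nm$ on $B(u,r)$. Then
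\[
\la\sigma_u\sigma_v\ra_t-\la\sigma_u\sigma_v\ra_{t^\circ}\geq m^2/32 .
\]
\end{lem}
\begin{proof}
Assume $r\geq4D$. We first bound the $\rho_{t^\circ}$-weight of the trails $u\to v$ that reach the sphere $\{|z-u|=r\}$. Let $U=\{r/2\leq|z-u|\leq2r\}$ and $\ell=r^{7/8}$. Put $s=1-\ell^{-2}$ on edges inside $U$ and $s=1$ elsewhere. Every trail satisfies
\[
1\leq s(\gamma)+d\,\ell^{-2}\,\#\{z\in\gamma\cap U\}.
\]
For the first term, cut at the first visit to the sphere and use \eqref{B3} and Lemma \ref{decay}. The weight in question is then at most
\[
Cr^{d-1}e^{-cr^{1/8}}+d\,\ell^{-2}\sum_{z\in U}G(u,z)G(z,v)\lesssim r^{4-d-7/4}\leq r^{-11/4}.
\]
Lemma \ref{trunc} and \eqref{conv} now give
\[
\la\sigma_u\sigma_v\ra_t-\la\sigma_u\sigma_v\ra_{t^\circ}\geq\frac{m^2}{16}-CN^2m^2D^{4-d}-Cr^{-11/4}.
\]
Since $m^2\geq r^{-5/2}$, it suffices to choose first $D$ and then $r_*$ large.
\end{proof}

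\begin{proof}[Proof of Proposition \ref{screen}]
By keeping only one parity class of $\log_2r_i$, we may assume that $r_{i+1}\geq4r_i$ and $W:=\sum_iw(R_i)\geq L/2$. Write $A_i=A\cap R_i$ and $m_i=M_{R_i}(br_i)$. Then $w(R_i)=m_i^2r_i^2$ and $m_i\geq r_i^{-5/4}$.

Take $\alpha,P$ from Lemma \ref{good} with $\eta=\epsilon/4$, and $D$ from Lemma \ref{energy}. Take $r_0\geq D$ so large that both lemmas apply. Say that $i$ is \emph{good} for a trail $\gamma:x\to y$ if the conclusion of Lemma \ref{good} holds for $\gamma$ with $r=r_i$. By Markov's inequality, the trails that fail
\begin{equation}\label{half}
\sum_{i\text{ good}}w(R_i)\geq W/2
\end{equation}
have $\rho_{t_\emptyset}$-weight at most $\frac12\epsilon\,\phi(x-y)$. Also $\rho_{t_A}\leq\rho_{t_\emptyset}$ on trails $x\to y$. It is therefore enough to show that \eqref{half} implies
\begin{equation}\label{kill}
\rho_{t_A}(\gamma)\leq e^{-c_1W}\rho_{t_\emptyset}(\gamma)
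\end{equation}
for some $c_1=c_1(d,N,\epsilon)>0$, and then to choose $L$ large.

\medskip\noindent\emph{Step 1: a ratio of partition functions.}
Fix such a trail $\gamma$. For lattice weights $t$ and $B\subset A$, let $(t,B)$ be $t$ together with ghost weight $1$ on $B$. Put
\[
\Psi(t)=\frac{Z(t,A)}{Z(t,\emptyset)},\qquad
\Delta_{t,B}(u,v)=\la\sigma_u\sigma_v\ra_{t,B}-\la\sigma_u\sigma_v\ra_{t,\emptyset}.
\]
By \eqref{dz} and (a), for every lattice edge $e$ and every $i$,
\begin{equation}\label{dpsi}
\frac{\partial\log\Psi}{\partial t_e}\geq\Delta_{t,A}(e)\geq\Delta_{t,A_i}(e)\geq0 .
\end{equation}
Ghost edges come last in the ordering, so $\tilde\gamma$ contains none of them. Thus
\[
\rho_{t_A}(\gamma)/\rho_{t_\emptyset}(\gamma)=\Psi(t_\emptyset\setminus\tilde\gamma)/\Psi(t_\emptyset).
\]

Let $F_i$ be the set of edges of $\gamma$ inside $\{9r_i\leq|z-y|\leq21r_i\}$. These sets are disjoint. For a small $\theta\leq1/2$, lower the weights on $F_n$ continuously from $t_c$ to $(1-\theta)t_c$. Then do the same on $F_{n-1}$, and so on down to $F_1$. Finally lower all the weights on $\tilde\gamma$ to $0$. The function $\Psi$ is non-increasing throughout.

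We estimate its decrease during stage $i$, for good $i$. Let $t$ denote the weights at any moment of that stage.

\medskip\noindent\emph{Step 2: the magnetisation persists.}
Let $u$ be one of the at least $\alpha r_i^2$ vertices given by Lemma \ref{good}. Follow $\gamma$ from its first visit to $u$ until it reaches a point $v$ with $|v-u|=D$. This stretch lies in $F_i$ and has at most $D'=d(2D+1)^d$ edges. By \eqref{input}, both $V_\gamma(u)$ and $V_\gamma(v)$ are at most $CD^{d-2}P$.

The edges altered so far, and the ball $B(u,r_i)$, are at distance at least $2r_i$ from $c_{R_i}$. By regularity, $m_{A_i}\leq Nm_i$ there. Each coupling has changed by at most $C\theta$. Integrating (b) and using \eqref{large}, we get
\[
\la\sigma_z\ra_{t,A_i}\geq\tfrac12m_i-C\theta Nm_iV_\gamma(z)\geq\tfrac14m_i\qquad(z=u,v),
\]
provided that $\theta$ is small in terms of $d,N,D,P$. Lemma \ref{energy} gives $\Delta_{t,A_i}(u,v)\geq m_i^2/32$.

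\medskip\noindent\emph{Step 3: passing to the edges of the trail.}
Let $\lambda(z)=\la\sigma_u\sigma_z\ra_{t,A_i}/\la\sigma_u\sigma_z\ra_{t,\emptyset}$. Then $\lambda(u)=1$ and $\lambda(v)\geq1+m_i^2/32$. Along the stretch, the denominator is at least $(t_c/2)^{D'}$ by (a). For an edge $zz'$ of the stretch, apply (c) with $\sigma_S=\sigma_u\sigma_z$ and $\sigma_T=\sigma_u\sigma_{z'}$. This gives
\[
\Delta_{t,A_i}(z,z')\geq(t_c/2)^{2D'}|\lambda(z)-\lambda(z')| .
\]
So the sum of $\Delta_{t,A_i}(e)$ over the stretch is at least $(t_c/2)^{2D'}m_i^2/32$.

The stretches start at distinct times, so each edge lies in at most $D'$ of them. Hence
\[
\sum_{e\in F_i}\Delta_{t,A_i}(e)\geq\frac{\alpha\,(t_c/2)^{2D'}}{32D'}\,w(R_i).
\]
By \eqref{dpsi}, stage $i$ lowers $\log\Psi$ by at least $\theta t_c$ times this amount. Summing over the good $i$ and using \eqref{half} proves \eqref{kill}.
\end{proof}

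\subsection{Proof of the upper bound in Theorem \ref{main}}\label{secupper}

We now show that charge is bounded by capacity.

\begin{prop}\label{charge}
There is $K=K(d)$ such that $q(Q)\leq K\kappa(Q)$ for every finite $A$ and every cube $Q$.
\end{prop}

\begin{proof}
We use induction on $\ell(Q)$. All constants below are independent of $K$, which is chosen last. We may assume $\emptyset\neq A\subset Q$, since intersecting $A$ with $Q$ does not change $q(R)$ or $\kappa(R)$ for $R\subset Q$.

Choose $x$ with $|x-c_Q|\geq b\ell(Q)$, and then $\Lambda$, so that \eqref{large} holds and $\ell(Q)^{d-2}\la\sigma_x\ra_{t_A}\geq q(Q)/2$. Define a measure $\mu$ on $A$ by
\[
\mu(B)=\ell(Q)^{d-2}\sum\big\{\rho_{t_A}(\gamma):\ \gamma:x\to\gh\text{ has its last step from }B\big\}.
\]
Then $q(Q)/2\leq\mu(Q)\leq q(Q)$.

\medskip\noindent\emph{Step 1: the mass of a subcube.}
Let $R\subsetneq Q$ and $\ell=\ell(R)$. The set $U=\{|v-c_R|\geq b\ell\}$ contains $x$. Apply Lemma \ref{cut} with $s=0$ on the ghost edges outside $R$ and $s'=1-\ell^{-2}$ on the edges inside $U$, all other factors being $1$. By Lemma \ref{decay}, $f(v)\lesssim q(R)\ell^{2-d}e^{-c|v-c_R|/\ell}$ on $U$. Hence
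\begin{equation}\label{sub}
\mu(R)\lesssim q(R)\,\ell(Q)^{d-2}\Big[\ell^{2-d}e^{-c|x-c_R|/\ell}+\ell^{-d}\sum_{v\in U}\Gamma_{t_A}(x,v)e^{-c|v-c_R|/\ell}\Big].
\end{equation}
Using $\Gamma_{t_A}\leq G$ and \eqref{tail}, we obtain
\begin{equation}\label{muq}
\mu(R)\lesssim q(R)\qquad(R\subset Q).
\end{equation}

\medskip\noindent\emph{Step 2: stopping cubes.}
We shall choose $N$, then a power of two $J\geq b$, then $\epsilon$. Proposition \ref{screen} then supplies $L$ and $r_0$, and we may take $r_0\geq J$.

Call $R\subset Q$ \emph{active} if $\ell(R)\geq r_0$ and $w(R)\geq\ell(R)^{-1/2}$. The \emph{stopping cubes} are the maximal active cubes $R\subset Q$ such that
\begin{itemize}
\item[(i)] $R$ is not $N$-regular, or
\item[(ii)] the sum of $w(R')$ over active $R'$ with $R\subset R'\subset Q$ is at least $L$.
\end{itemize}
We claim that the parameters can be chosen so that every stopping cube satisfies
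\begin{equation}\label{stop}
\mu(R)\leq\tfrac1{24}K\kappa(R).
\end{equation}

In case (i), let $b'$ be the least power of two with $b'\geq b$, and divide $R$ into cubes $R''$ of side $\ell(R)/b'$. By subadditivity, $M_R(2\ell(R))\leq\sum_{R''}M_{R''}(b\ell(R''))$. So \eqref{muq}, the inductive hypothesis and \eqref{kappa} give
\[
\mu(R)\lesssim q(R)\lesssim N^{-1}\sum_{R''}q(R'')\lesssim N^{-1}K\kappa(R).
\]
We fix $N$ so that \eqref{stop} follows.

Now suppose that (ii) holds and (i) does not. By maximality, all active cubes between $R$ and $Q$ are $N$-regular. Divide $R$ into $J^d$ cubes $R''$ of side $\ell(R)/J$. Proposition \ref{screen} gives $\Gamma_{t_A}(x,v)\leq\epsilon\,\phi(x-v)$ whenever $|v-c_{R''}|\leq\ell(R)$. Insert this in \eqref{sub} for $R''$, and use \eqref{tail} with $a=\ell(R)$ for the remaining terms. We obtain $\mu(R'')\lesssim(\epsilon+e^{-cJ})q(R'')$. By the inductive hypothesis and \eqref{kappa},
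\[
\mu(R)\lesssim J^d(\epsilon+e^{-cJ})K\kappa(R).
\]
Taking $J$ large and then $\epsilon$ small proves \eqref{stop}.

\medskip\noindent\emph{Step 3: comparison with the equilibrium potential.}
Let $a$ attain the minimum in Lemma \ref{equil} for $Q$, and write $\kappa=\kappa(Q)$. Let $\mathcal S$ be the family of stopping cubes $R$ with $\sum_{R\subsetneq R'\subset Q}a(R')\leq1/2$.

For $R\in\mathcal S$, the function $2a$ restricted to the subcubes of $R$ is allowed in Lemma \ref{equil} for $R$. The cubes of $\mathcal S$ are disjoint, so $\sum_{R\in\mathcal S}\kappa(R)\leq2^{3/2}\kappa$. By \eqref{stop},
\begin{equation}\label{partone}
\mu\Big(\bigcup\mathcal S\Big)\leq\tfrac18K\kappa .
\end{equation}

Call a subcube of $Q$ \emph{free} if it is not contained in a stopping cube. Every $z\in A\setminus\bigcup\mathcal S$ satisfies $\sum_{R\ni z,\ R\text{ free}}a(R)\geq1/2$. On the other hand, the stopping rule and the bound $w(R)\leq\ell(R)^2$ show that, for every $z$,
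\[
\sum_{R\ni z,\ R\text{ free}}w(R)\leq L':=L+2r_0^2+4 .
\]
By H\"older's inequality and \eqref{muq},
\begin{align*}
\mu\Big(Q\setminus\bigcup\mathcal S\Big)&\leq2\sum_{R\text{ free}}a(R)\mu(R)
\leq2\kappa^{2/3}\Big(\sum_{R\text{ free}}\mu(R)^3\ell(R)^{6-2d}\Big)^{1/3}\\
&\leq C\kappa^{2/3}\Big(\sum_{R\text{ free}}\mu(R)w(R)\Big)^{1/3}
\leq C\kappa^{2/3}\big(L'\mu(Q)\big)^{1/3}\\
&\leq\tfrac12\mu(Q)+C_1\sqrt{L'}\,\kappa ,
\end{align*}
where $C_1$ depends only on $d$. Adding \eqref{partone} gives
\[
q(Q)\leq2\mu(Q)\leq\tfrac12K\kappa+4C_1\sqrt{L'}\,\kappa .
\]
So $K=8C_1\sqrt{L'}$ closes the induction. When $\ell(Q)<r_0$ there are no stopping cubes and the inductive hypothesis is not used, so the same argument starts the induction.
\end{proof}

To complete the proof of Theorem \ref{main}, suppose first that $2^k\geq2b$. Cover $S_k(x)$ by boundedly many cubes $Q$ that meet it and have $2^k/(4b)<\ell(Q)\leq2^k/(2b)$. Then $|x-c_Q|\geq b\ell(Q)$. Apply Proposition \ref{charge} and \eqref{kappa} to the set $A\cap S_k(x)$. By subadditivity,
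\[
m_{A\cap S_k(x)}(x)\lesssim2^{-k(d-2)}\Capa\big(A\cap S_k(x)\big).
\]
This also holds when $2^k<2b$, since non-empty sets have capacity at least $c$. Summing over $k$, again by subadditivity, gives the upper bound in \eqref{wiener}.\qed

\section{Examples}

\begin{proof}[Proof of Corollary \ref{far}]
The set $A$ meets at most two of the shells $S_k(x)$, and these have $2^k\asymp r$. One of them carries at least half of the minimising measure in \eqref{cap}. Restricting the measure to this shell and normalising shows that $\Capa(A\cap S_k(x))\geq8^{-1/2}\Capa(A)$. The result follows from Theorem \ref{main} and the monotonicity of capacity.
\end{proof}

For flat sets the capacity can be read off from Lemma \ref{wolff}.

\begin{prop}\label{cubes}
Let $0\leq p<d$, $n\geq2$ and $F=\{1,\dots,n\}^{d-p}\times\{0\}^p$. Then
\[
\Capa(F)\asymp
\begin{cases}
n^{d-3}&(p\leq2),\\
n^{d-3}(\log n)^{-1/2}&(p=3),\\
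n^{d-p}&(p\geq4).
\end{cases}
\]
\end{prop}
\begin{proof}
For dyadic $\ell\leq n$, the number of cubes of side $\ell$ that meet $F$ is of order $(n/\ell)^{d-p}$. By convexity, every probability measure $\mu$ on $F$ has $\sum_{\ell(R)=\ell}\mu(R)^3\gtrsim(\ell/n)^{2(d-p)}$. The uniform measure attains this order for all such $\ell$. Larger cubes contribute $O(n^{6-2d})$ to $\E(\mu)$. Hence
\[
\Capa(F)^{-2}\asymp n^{-2(d-p)}\sum_{\ell\leq n\text{ dyadic}}\ell^{6-2p},
\]
which gives the three cases.
\end{proof}

\begin{proof}[Proof of Corollary \ref{flat}]
The set $A\cap S_k(x)$ is empty when $2^{k+1}\leq r$. Otherwise it lies in a $(d-p)$-dimensional box of side $C2^k$, and once $2^k\geq Cr$ it contains one of side $c2^k$. For these $k$, Proposition \ref{cubes} shows that the terms of \eqref{wiener} have order $2^{-k}$, $2^{-k}k^{-1/2}$ and $2^{k(2-p)}$ in the three cases. In each case the series is comparable to its term with $2^k\asymp r$.
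\end{proof}

The same computation with $p=0$ applies to $A=\{|z|>n\}$ and gives $m_A(0)\asymp1/n$.

\end{document}
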